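\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Reom}{\operatorname{Re}\Omega}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\graph}{graph}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Area-minimising cycles asymptotic to the Harvey--Lawson cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the entire area-minimising $3$-cycles, in any codimension, whose tangent cone at infinity is the Harvey--Lawson $T^2$-cone: they are the translates of the cone and of its special Lagrangian smoothings. We show that this fails for stationary cycles, by constructing complete minimal submanifolds with the same cone which are not Lagrangian. We also deduce that a minimiser close to the cone has at most one singular point.
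\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an integral current without boundary in $\R^N$, which minimises area in every ball and has Euclidean volume growth. By the monotonicity formula, $T$ has a tangent cone at infinity, and it is natural to ask how far this cone determines $T$. The question matters for regularity theory, because entire minimisers are the models for the ways in which a sequence of minimisers can degenerate to a conical singularity.

In this note we answer it for the Harvey--Lawson cone, the basic singularity of special Lagrangian $3$-folds. We do not assume that $T$ is smooth, symmetric or calibrated, nor that it converges to the cone at any particular rate.

\subsection*{Minimisers with a prescribed cone}

For hypersurfaces, the model result is due to Simon--Solomon \cite{SS}: up to translation, a minimiser asymptotic to a minimising quadratic cone is either the cone or a leaf of the Hardt--Simon foliation \cite{HS}. Mazet \cite{Maz} treated the remaining quadratic cones, and Edelen--Spolaor \cite{ES} used the classification to describe minimal hypersurfaces near a minimising quadratic cone. These arguments rely on comparison principles which are special to codimension one.

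Results in higher codimension are more recent. Edelen--Franco Reyna--Minter showed that entire area-minimising surfaces in $\R^4$ with quadratic area growth are algebraic \cite{EFM1}, and classified the entire area-minimising surfaces of density two in $\R^N$ \cite{EFM2}. Lee \cite{Lee} and Li--Wang \cite{LW} study stationary cycles asymptotic to a pair of oriented planes, a problem considered for exact special Lagrangians in \cite{IJO}. In all of these works, the cone is a union of planes.

\subsection*{The Harvey--Lawson cone}

Let $\mathcal{A}\subset\R^3$ be the union of the three closed positive coordinate half-axes. For $a\in\mathcal{A}$, set
\begin{align}\label{eq:La}
L_a=\left\{z\in\C^3 \;:\; |z_1|^2-a_1=|z_2|^2-a_2=|z_3|^2-a_3,\quad z_1z_2z_3\in[0,\infty)\right\}.
\end{align}
Harvey--Lawson \cite{HL} showed that these sets are special Lagrangian, and hence area-minimising. The set $C:=L_0$ is a cone over a flat torus. For $a\neq0$, $L_a$ is a smooth copy of $S^1\times\R^2$ asymptotic to $C$. The transitions between the three families of smoothings are central to Joyce's study of special Lagrangian singularities \cite{Joy}.

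The closest earlier result to ours is due to Imagi \cite{Ima}, who showed that the translates of the $L_a$ are the only \emph{special Lagrangians} asymptotic to $C$. As far as we know, it has remained open whether there are other area-minimisers with this cone.

\subsection*{Main results and plan of the paper}

Throughout, we view $\C^3$ as a subspace of $\R^N$ with $N\geq6$, and we classify cycles up to an overall choice of orientation.

\begin{thmx}\label{thm:A}
Let $T$ be an area-minimising integral $3$-cycle in $\R^N$ which has $C$, with multiplicity one, as a tangent cone at infinity. Then $T$ is a translate of $L_a$ for some $a\in\mathcal{A}$.
\end{thmx}

This applies, for example, to associative cycles in $\R^7$.

The difficulty in the proof is that $C$ carries a two-dimensional space of bounded Jacobi fields
\[
v_b(z)=\left(b_1\frac{z_1}{|z_1|},\,b_2\frac{z_2}{|z_2|},\,b_3\frac{z_3}{|z_3|}\right),\qquad b_1+b_2+b_3=0,
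\]
which do not preserve the Lagrangian condition. For stationary cycles these fields are the only obstruction to the classification, and they do occur.

\begin{thmx}\label{thm:B}
Let $T$ be a stationary integral $3$-cycle in $\R^N$ which has $C$, with multiplicity one, as a tangent cone at infinity. After a translation, the end of $T$ is the graph over $C$ of $v_b+O(r^{-3/4})$ for some $b$. Moreover
\begin{enumerate}
\item if $b=0$, then $T=L_a$ for some $a\in\mathcal{A}$;
\item if $b\neq0$, then $T$ is not area-minimising;
\item there is a one-parameter family of smooth, properly embedded examples $M_\alpha\cong S^1\times\R^2$ in $\C^3$, $\alpha\in(0,\tfrac{\pi}{4})$, with $b\neq0$.
\end{enumerate}
\end{thmx}

Theorem \ref{thm:A} follows at once from (1) and (2). The main new step is (2). At infinity, the three families of smoothings displace the cone in three directions, which lie at angles of $2\pi/3$ in the plane of the vectors $b$. Whatever the value of $b\neq0$, one of these directions is within $\pi/3$ of it. Replacing a large piece of $T$ by a suitably scaled smoothing from that family then reduces the area.

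Finally, Theorem \ref{thm:A} controls how a Harvey--Lawson singularity can break up.

\begin{thmx}\label{thm:C}
Let $T_k$ be area-minimising integral $3$-currents without boundary in $B_1\subset\R^N$, with uniformly bounded mass, which converge weakly to $C$. For large $k$, $T_k$ has at most one singular point in $B_{1/2}$, and every tangent cone at such a point is congruent to $C$.
\end{thmx}

We do not classify the stationary cycles with $b\neq0$. In particular, we do not know whether they must be $T^2$-invariant.

In \S\ref{section:SL}, we fix notation and compute the failure of a graph over $C$ to be calibrated. We prove parts (1) and (2) of Theorem \ref{thm:B} in \S\ref{section:asymptotic}. The examples in part (3) are constructed in \S\ref{section:examples}, by studying an ODE system. The final section \S\ref{section:local} contains the proof of Theorem \ref{thm:C}.

\section{Special Lagrangian geometry}\label{section:SL}

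We refer to \cite{Sim83} for the theory of currents and varifolds. A \emph{cycle} will mean an integer multiplicity rectifiable $3$-current in $\R^N$, of locally finite mass and without boundary. It is \emph{stationary} if its associated varifold is.

\subsection{The excess}

Let $\Omega=dz_1\wedge dz_2\wedge dz_3$, pulled back to $\R^N$ by orthogonal projection. By \cite{HL}, the form $\Reom$ is a calibration. The planes which it calibrates are the special Lagrangian planes of $\C^3$: these are Lagrangian, and $\operatorname{Im}\Omega$ vanishes on them.

\begin{definition}
The \emph{excess} of a compactly supported integral $3$-current $S$ is
\[
E(S):=\M(S)-S(\Reom).
\]
\end{definition}

The excess is the integral over $S$ of a non-negative function of the oriented tangent plane, which vanishes exactly on the special Lagrangian planes. Since $\Reom$ is exact,
\begin{align}\label{eq:compare}
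E(S)-E(S')=\M(S)-\M(S')\qquad\text{whenever }\partial S=\partial S'.
\end{align}

\subsection{Invariant submanifolds}

Let $G\cong T^2$ be the diagonal subgroup of $\mathrm{SU}(3)$. A curve $q=(q_1,q_2,q_3)$ in $(0,\infty)^3\subset\C^3$ sweeps out a $G$-invariant $3$-fold
\[
M_q=\left\{\left(q_1e^{i\varphi_1},q_2e^{i\varphi_2},q_3e^{i\varphi_3}\right)\;:\;\varphi_1+\varphi_2+\varphi_3=0\right\}.
\]
Write $P(q)=q_1q_2q_3$. The orbit through $q$ is orthogonal to $\R^3$, and its area is $4\pi^2V(q)$, where
\[
V^2=|\nabla P|^2=q_1^2q_2^2+q_2^2q_3^2+q_3^2q_1^2.
\]
We orient $M_q$ so that $\int_{M_q}\Reom=4\pi^2\int_q dP$. Then
\begin{align}\label{eq:invariantexcess}
E(M_q)=4\pi^2\int\left(|\nabla P|\,|\dot q|-\langle\nabla P,\dot q\rangle\right)dt.
\end{align}
The submanifold $L_a$ is swept out by the curve $q_j=\sqrt{t+a_j}$, $t\geq0$, which is tangent to $\nabla P$. The cone $C$ is swept out by $\sigma\mapsto\sigma\one$, where $\one=(1,1,1)$. We use $\sigma$ as a coordinate on $C$, so that the distance to the vertex is $r=\sqrt3\,\sigma$.

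Let $\Pi\subset\R^3$ be the plane orthogonal to $\one$. A function $w(\sigma)$ with values in $\Pi$ defines a normal vector field
\[
v_w=\left(w_1e^{i\varphi_1},w_2e^{i\varphi_2},w_3e^{i\varphi_3}\right)
\]
on $C$, whose graph is swept out by the curve $\sigma\one+w(\sigma)$. For constant $w=b$, this is the field $v_b$ of the introduction.

\begin{lemma}\label{lemma:excess}
Fix $\delta\in(0,1)$ and a smooth function $w:[\delta,1]\to\Pi$. Let $u_\epsilon$ be normal fields on $C\cap\{\delta\leq\sigma\leq1\}$ such that $u_\epsilon/\epsilon\to v_w$ in $C^1$ as $\epsilon\to0$. Then
\[
\lim_{\epsilon\to0}\epsilon^{-2}E(\graph u_\epsilon)=2\pi^2\int_\delta^1|(\sigma w)'|^2\,d\sigma.
\]
\end{lemma}

\begin{proof}
The excess of $\graph u$ is the integral over $C$ of a smooth non-negative function of $(u,\nabla u)$. This function vanishes at $(0,0)$, and so it vanishes there to second order. Hence the limit exists and depends only on $v_w$, and we may take $u_\epsilon=\epsilon v_w$.

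Along the curve $q=\sigma\one+\epsilon w$, we have
\[
q'=\one+\epsilon w',\qquad \nabla P=\sigma^2\left(\one-\epsilon w/\sigma\right)+O(\epsilon^2).
\]
The angle between these vectors is $\epsilon|w'+w/\sigma|/\sqrt3+O(\epsilon^2)$, and the product of their lengths is $3\sigma^2+O(\epsilon)$. The integrand in \eqref{eq:invariantexcess} is therefore $\tfrac12\epsilon^2|(\sigma w)'|^2+O(\epsilon^3)$.
\end{proof}

We will also need the shape of $L_{\epsilon a}$ for small $\epsilon>0$. Expanding $\sqrt{t+\epsilon a_j}$ shows that $L_{\epsilon a}$ is the union of a compact piece and the graph of a normal field $\ell_\epsilon$ over $\{\sigma\geq\delta\}$, where
\begin{align}\label{eq:smoothing}
\ell_\epsilon/\epsilon\to v_{c/\sigma}\quad\text{in }C^1,\qquad c=\tfrac12\operatorname{pr}_\Pi(a).
\end{align}
As $a$ ranges over $\mathcal{A}$, the vector $c$ ranges over three rays in $\Pi$, meeting at angles of $2\pi/3$.

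\section{Cycles asymptotic to the cone}\label{section:asymptotic}

For a tensor $v$ on the end of $C$, the notation $v=O(r^\gamma)$ will mean that $|\nabla^jv|\leq K_jr^{\gamma-j}$ for all $j\geq0$.

\subsection{Jacobi fields}

Let $\Sigma$ be the link of $C$. If we trivialise the normal bundle along rays, the Jacobi operator of $C$ takes the form
\[
\mathcal{J}=\partial_r^2+2r^{-1}\partial_r-r^{-2}\mathcal{L},
\]
where $\mathcal{L}$ is a self-adjoint elliptic operator on the normal bundle of $\Sigma$ in $S^{N-1}$. Thus $r^\gamma f$ is a Jacobi field if and only if $\mathcal{L}f=\gamma(\gamma+1)f$. If this has a non-zero solution, we call $\gamma$ a \emph{rate} of $\mathcal{J}$. The Jacobi fields of $\Sigma$ in the sphere are the solutions of $\mathcal{L}f=2f$.

The spectrum of $\Sigma$, used in the next proof, is well known from the special Lagrangian theory \cite{Joy,Has}.

\begin{lemma}\label{lemma:spectrum}
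The two lowest eigenvalues of $\mathcal{L}$ are $0$ and $2$. Moreover
\begin{enumerate}[\normalfont(i)]
\item the kernel consists of the fields $p^\perp+v_b$, with $p\in\R^N$ and $b\in\Pi$;
\item the $2$-eigenspace consists of the normal parts of Killing fields of $S^{N-1}$.
\end{enumerate}
In particular, the only rate of $\mathcal{J}$ in $(-1,1)$ is $0$.
\end{lemma}

\begin{proof}
The metric on $\Sigma$ is $\tfrac13\sum_jd\varphi_j^2$. The function $e^{i(m\varphi_1+n\varphi_2)}$ has eigenvalue $2(m^2-mn+n^2)$, so the lowest eigenvalues of $\Sigma$ are $0,2,6$, with multiplicities $1,6,6$. We write each eigenvalue as $k(k+1)$ with $k\geq0$, so that these three correspond to $k=0,1,2$. The eigenfunctions with $k=1$ are the real-linear functions on $\C^3$.

In each direction orthogonal to $\C^3$, the operator $\mathcal{L}$ is the Laplacian of $\Sigma$. The eigenfunctions with $k=0$ give translations, and those with $k=1$ give rotations, as required.

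Within $\C^3$, the complex structure identifies normal fields with $1$-forms on $C$, and $-\mathcal{J}$ with the Hodge Laplacian \cite{Oh,McL}. Let $\phi$ be an eigenfunction of $\Sigma$, and let $\eta$ be a co-closed $1$-form on $\Sigma$ which is an eigenform of the Hodge Laplacian, in each case with eigenvalue $k(k+1)$. The following $1$-forms on $C$ are harmonic, and they give the eigenvalues of $\mathcal{L}$ shown.
\[
\begin{array}{c|c|c}
\text{$1$-form}&\text{rate}&\text{eigenvalue of }\mathcal{L}\\ \hline
d(r^k\phi),\ k>0&k-1&k(k-1)\\
d(r^{-k-1}\phi)&-k-2&(k+1)(k+2)\\
r^{k+1}\eta&k&k(k+1)
\end{array}
\]
The first two rows are differentials of harmonic functions. For the third row, the Hodge Laplacian of $f(r)\eta$ is $\left(-f''+k(k+1)r^{-2}f\right)\eta$. On $\Sigma$, these forms span all the sections $\phi\,dr$, $d\phi$ and $\eta$, so by Hodge theory the list is complete. The co-closed eigenforms are the two harmonic forms, for $k=0$, and the forms $*d\phi$, for $k>0$.

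It follows that there are no eigenvalues below $2$ other than $0$. The kernel comes from the first row with $k=1$, which gives the translations, and from the third row with $k=0$, which gives the fields $v_b$.

The eigenvalue $2$ comes from the three rows with $k=2,0,1$ respectively, and so has multiplicity $6+1+6=13$. An element of $\mathfrak{so}(6)$ which is tangent to $\Sigma$ restricts to a Killing field of a flat torus. It is determined by this restriction, since $\Sigma$ spans $\C^3$. Hence the normal parts of elements of $\mathfrak{so}(6)$ span a space of dimension at least $15-2=13$, which must be the whole eigenspace.
\end{proof}

\subsection{Asymptotics}

We recall two standard results. The first is the theorem of Allard--Almgren on integrable cones; see also \cite{Sim85} for cones at infinity.

\begin{prop}[\cite{AA,Sim85}]\label{prop:AA}
Suppose that a stationary integral varifold in $\R^N$ has a tangent cone at infinity which has multiplicity one and a smooth link. Suppose also that every Jacobi field of the link is the normal part of a Killing field of the sphere. Then, outside a compact set, the varifold is the multiplicity one graph over this cone of a normal field $v=O(r^\gamma)$, for some $\gamma<1$.
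\end{prop}

The second is proved by separation of variables. No logarithms appear, because $-\tfrac14$ is not an eigenvalue on the link.

\begin{prop}[\cite{CHS,LM}]\label{prop:linear}
Let $\gamma'<\gamma$, where $\gamma'$ is not a rate of $\mathcal{J}$. If $v=O(r^\gamma)$ and $\mathcal{J}v=O(r^{\gamma'-2})$, then $v$ is a finite sum of homogeneous Jacobi fields with rates in $(\gamma',\gamma]$, up to an error $O(r^{\gamma'})$. The same holds for the Laplacian on functions, whose only rate in $(-1,1)$ is $0$.
\end{prop}

For the rest of this section, $T$ is a stationary cycle which has $C$, with multiplicity one, as a tangent cone at infinity.

\begin{lemma}\label{lemma:expansion}
After a translation, $T$ coincides outside a compact set with the graph of a normal field
\begin{align}\label{eq:expansion}
v=v_b+O(r^{-3/4}),\qquad b\in\Pi.
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:spectrum} and Proposition \ref{prop:AA}, the end of $T$ is the graph of some $v=O(r^\gamma)$ with $\gamma<1$. The minimal surface equation is scale-invariant and has linearisation $\mathcal{J}$, so $\mathcal{J}v=O(r^{2\gamma-3})$. We may therefore apply Proposition \ref{prop:linear} with any $\gamma'\in[2\gamma-1,\gamma)$ which is not a rate.

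There are no rates in $(0,1)$. As long as $\gamma>\tfrac12$, we can thus replace $\gamma$ by $2\gamma-1$, and after finitely many steps we have $v=O(r^{1/2})$. One further step gives $v=O(r^{1/8})$. A last step, with $\gamma'=-\tfrac34$, gives
\[
v=p^\perp+v_b+O(r^{-3/4}).
\]
Translating $T$ by $-p$ changes $v$ by $-p^\perp+O(r^{-1})$.
\end{proof}

We fix this translation. Since the end is connected and $\partial T=0$, we may assume that it has the orientation of $C$. For large $s$, let $T(s)$ be the compactly supported current obtained by removing the graph of $v$ over $\{\sigma>s\}$ from $T$.

\subsection{Minimisers}

We can now prove part (2) of Theorem \ref{thm:B}.

\begin{prop}\label{prop:minimiser}
If $T$ is area-minimising, then $b=0$.
\end{prop}

\begin{proof}
Suppose that $b\neq0$. Let $S_\epsilon$ be the image of $T(1/\epsilon)$ under dilation by $\epsilon$. It minimises area for its boundary, and away from the origin it is the graph of $u_\epsilon(x)=\epsilon v(x/\epsilon)$. By \eqref{eq:expansion}, $u_\epsilon/\epsilon\to v_b$ in $C^1$ on $\{\delta\leq\sigma\leq1\}$, for every $\delta>0$. The integrand of the excess is non-negative, so applying Lemma \ref{lemma:excess} with $w=b$, and letting $\delta\to0$, gives
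\begin{align}\label{eq:lower}
\liminf_{\epsilon\to0}\epsilon^{-2}E(S_\epsilon)\geq2\pi^2|b|^2.
\end{align}

We now construct a competitor. One of the three rays in \eqref{eq:smoothing} makes an angle of at most $\pi/3$ with $b$. Choose $a\in\mathcal{A}$ so that $c=\tfrac12\operatorname{pr}_\Pi(a)$ lies on this ray and $|c|=\tfrac12|b|$. Then
\[
|b-c|^2\leq|b|^2-\tfrac12|b|^2+\tfrac14|b|^2=\tfrac34|b|^2.
\]
Set $\delta=\tfrac15$ and $\chi(\sigma)=(1-\sigma)/(1-\delta)$. On $\{\delta\leq\sigma\leq1\}$, define
\begin{align*}
w&=\sigma^{-1}\left(\chi c+(1-\chi)b\right),\\
u'_\epsilon&=\epsilon v_w+\chi\left(\ell_\epsilon-\epsilon v_{c/\sigma}\right)+(1-\chi)\left(u_\epsilon-\epsilon v_b\right).
\end{align*}
Then $u'_\epsilon=\ell_\epsilon$ where $\sigma=\delta$, and $u'_\epsilon=u_\epsilon$ where $\sigma=1$. Moreover, $u'_\epsilon/\epsilon\to v_w$ in $C^1$.

Let $S'_\epsilon$ be the sum of $\graph u'_\epsilon$ and the compact piece of $L_{\epsilon a}$ bounded by the graph of $\ell_\epsilon$ over $\{\sigma=\delta\}$. Then $\partial S'_\epsilon=\partial S_\epsilon$. The piece of $L_{\epsilon a}$ has zero excess, so Lemma \ref{lemma:excess} gives
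\[
\lim_{\epsilon\to0}\epsilon^{-2}E(S'_\epsilon)=2\pi^2\,\frac{|b-c|^2}{1-\delta}\leq\frac{15}{16}\cdot2\pi^2|b|^2.
\]
By \eqref{eq:lower} and \eqref{eq:compare}, we have $\M(S'_\epsilon)<\M(S_\epsilon)$ for small $\epsilon$, which is a contradiction.
\end{proof}

\subsection{Decaying cycles}

We turn to part (1) of Theorem \ref{thm:B}, where $T$ is only assumed to be stationary. We will first show that $T$ is calibrated, and then that it inherits the symmetry of the cone.

\begin{lemma}\label{lemma:calibrated}
If $b=0$, then $T$ is calibrated by $\Reom$.
\end{lemma}

\begin{proof}
Let $\Gamma=\partial T(s)$, let $\nu$ be its outward conormal, and let $K(s)$ be the cone over $\Gamma$ with vertex at the origin. The first variation formula for the position vector field gives
\[
3\,\M(T(s))=\int_\Gamma\langle x,\nu\rangle\leq\int_\Gamma\left|\operatorname{pr}_{(T_x\Gamma)^\perp}x\right|=3\,\M(K(s)).
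\]
Hence $E(T(s))\leq E(K(s))$, by \eqref{eq:compare}.

The cone $K(s)$ is the graph over $\{\sigma\leq s\}$ of a homogeneous field $u$ of degree one. By \eqref{eq:expansion}, $|u|/r+|\nabla u|$ is bounded by a multiple of $s^{-7/4}$. The integrand of the excess vanishes to second order, so $E(K(s))$ is bounded by a multiple of $s^3\cdot s^{-7/2}$, which tends to zero. Since $E(T(s))$ is non-negative and non-decreasing in $s$, it vanishes identically.
\end{proof}

Write $\nabla^T$ for the tangential gradient. A smooth function $f$ on $\R^N$ is \emph{subharmonic on $T$} if
\[
\int\langle\nabla^Tf,\nabla^T\psi\rangle\,d\|T\|\leq0
\]
for all smooth, compactly supported $\psi\geq0$. By stationarity, this holds if the Hessian of $f$ has non-negative trace on almost every tangent plane. It also holds if $\nabla^Tf=0$ almost everywhere.

\begin{lemma}\label{lemma:max}
If $f\geq0$ is subharmonic on $T$ and tends to zero at infinity along $\spt T$, then $f=0$ on $\spt T$.
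\end{lemma}

\begin{proof}
Let $h:\R\to[0,\infty)$ be smooth and non-decreasing, and suppose that it vanishes near $0$. Then $h(f)$ vanishes on $\spt T$ outside a compact set, so we may use it as a test function. This gives $\int h'(f)|\nabla^Tf|^2\leq0$, and hence $\nabla^Th(f)=0$ almost everywhere. Stationarity for the vector field $h(f)x$ now gives $3\int h(f)\,d\|T\|=0$. Since $h$ is arbitrary, the lemma follows.
\end{proof}

The remaining step is essentially Imagi's theorem \cite{Ima}, and rests on the fact that moment maps are harmonic on special Lagrangians; cf.\ \cite{Joy}. We include a proof in our setting.

\begin{prop}\label{prop:decay}
If $b=0$, then $T=L_a$ for some $a\in\mathcal{A}$.
\end{prop}

\begin{proof}
The squared distance to $\C^3$ is convex, and tends to zero along the end of $T$. So $\spt T\subset\C^3$ by Lemma \ref{lemma:max}. By Lemma \ref{lemma:calibrated}, almost every tangent plane of $T$ is special Lagrangian.

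For $j=1,2$, let $\mu_j=|z_j|^2-|z_3|^2$. The Hessian of each $|z_j|^2$ has trace $2$ on any Lagrangian plane, so $\mu_j$ is harmonic on $T$. Regard $\mu_j$ as a function on the end of $C$, using the graph of $v=O(r^{-3/4})$. Then $\mu_j=O(r^{1/4})$, and the metric of the graph differs from that of $C$ by $O(r^{-7/4})$. Hence $\Delta_C\mu_j=O(r^{-7/2})$, and Proposition \ref{prop:linear} shows that $\mu_j$ tends to a constant $m_j$. Applying Lemma \ref{lemma:max} to $(\mu_j-m_j)^2$, we find that $\mu_j=m_j$ on $\spt T$.

Thus $\nabla\mu_j$ is normal to almost every tangent plane. These planes are Lagrangian, so they contain the generators
\[
X_1=i(z_1,0,-z_3),\qquad X_2=i(0,z_2,-z_3)
\]
of $G$. For $\zeta=z_1z_2z_3$, we have $\Omega(X_1,X_2,\cdot)=-d\zeta$. As $\operatorname{Im}\Omega$ vanishes on the tangent planes, it follows that $\nabla^T\operatorname{Im}\zeta=0$ almost everywhere. In particular, $\operatorname{Im}\zeta$ is equal to a constant $m_3$ on the connected end. Applying Lemma \ref{lemma:max} to $(\operatorname{Im}\zeta-m_3)^2$ shows that $\spt T$ lies in
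\[
Z=\left\{z\in\C^3\;:\;|z_1|^2-a_1=|z_2|^2-a_2=|z_3|^2-a_3,\quad\operatorname{Im}\zeta=m_3\right\},
\]
for some $a\in\R^3$. We normalise $a$ so that $\min_ja_j=0$.

On $Z$, write $|z_j|^2=t+a_j$ with $t\geq0$. Then $|\zeta|^2=\prod_j(t+a_j)$ increases strictly from $0$ to $\infty$ with $t$. So $\zeta$ maps $Z$ onto the line $\{\operatorname{Im}\zeta=m_3\}$, and each fibre is a single $G$-orbit.

Let $Z^*\subset Z$ be the subset on which at most one coordinate vanishes. There, $G$ acts freely and $(\mu_1,\mu_2,\operatorname{Im}\zeta)$ is a submersion, so $Z^*$ is a smooth $3$-manifold. By the constancy theorem, $T$ has constant multiplicity on each component of $Z^*$. Since $\operatorname{Re}\zeta\to+\infty$ along the end of $T$, this multiplicity is one where $\operatorname{Re}\zeta$ is large and positive, and zero where it is large and negative. Therefore $Z^*$ is disconnected, and so $Z^*\neq Z$.

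This can only happen if $m_3=0$ and at least two of the $a_j$ vanish, that is, $a\in\mathcal{A}$. In that case $Z\setminus Z^*=\{\zeta=0\}\cap Z$ is a circle or a point, and the components of $Z^*$ are given by $\zeta>0$ and $\zeta<0$. Hence $T=L_a$.
\end{proof}

Lemma \ref{lemma:expansion} and Propositions \ref{prop:minimiser} and \ref{prop:decay} prove Theorem \ref{thm:B}, apart from part (3). This completes the proof of Theorem \ref{thm:A}.

\section{Invariant minimal submanifolds}\label{section:examples}

We now show that area-minimality cannot be weakened to stationarity in Theorem \ref{thm:A}, using the reduction of Hsiang--Lawson \cite{HsL}.

The submanifold $M_q$ is invariant under both $G$ and complex conjugation, so its mean curvature along $q$ is tangent to $\R^3$. Hence $M_q$ is minimal if and only if $q$ is a geodesic of the metric $V^2|dq|^2$. If we parametrise the curve so that $|\dot q|=V$, the geodesic equation becomes
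\begin{align}\label{eq:ode}
\ddot q_j=q_j\left(|q|^2-q_j^2\right),\qquad j=1,2,3.
\end{align}
The quantity $|\dot q|^2-V^2$ is conserved by \eqref{eq:ode}. The special Lagrangians $L_a$ come from the first-order system $\dot q=\nabla P$.

\subsection{Local solutions}

We first solve \eqref{eq:ode} near the singular orbit through $e_3=(0,0,1)$.

\begin{lemma}\label{lemma:local}
For each $\alpha\in(0,\tfrac\pi4)$, there is a solution of \eqref{eq:ode} near $t=-\infty$ which satisfies $|\dot q|=V$, and is given by a convergent power series in $\xi=e^t$,
\[
q=e_3+\xi(\cos\alpha,\sin\alpha,0)+O(\xi^2).
\]
The functions $q_1,q_2$ are odd in $\xi$, and $q_3$ is even.
\end{lemma}

\begin{proof}
Write $q=e_3+Y$, with $Y=\xi(\cos\alpha,\sin\alpha,0)+U$. Then \eqref{eq:ode} reads
\[
\left((\xi\partial_\xi)^2-\operatorname{diag}(1,1,0)\right)U=Q(Y),
\]
where $Q$ is a polynomial vanishing to second order at $0$. On power series $U=\sum_{n\geq2}U_n\xi^n$, with the norm $\sum|U_n|\xi_0^n$, the operator on the left has an inverse of norm at most $\tfrac13$. For small $\xi_0$, the contraction mapping principle gives a unique solution in the ball of radius $\xi_0$.

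The parity statement follows from uniqueness and the symmetry $(\xi,q_1,q_2)\mapsto-(\xi,q_1,q_2)$. The conserved quantity $|\dot q|^2-V^2$ tends to zero as $t\to-\infty$, so it vanishes.
\end{proof}

\subsection{Complete solutions}

Extend this solution to its maximal interval of existence, and write $\rho=|q|$. Near $t=-\infty$, all of the $q_j$ and $\dot q_j$ are positive, and these inequalities are preserved by \eqref{eq:ode}. Each $q_j$ is therefore increasing and convex. Since a bounded solution can be continued, it follows that $\rho\to\infty$.

\begin{lemma}\label{lemma:limit}
As $\rho\to\infty$, both $q/|q|$ and $\dot q/|\dot q|$ converge to $\one/\sqrt3$.
\end{lemma}

\begin{proof}
Set $\omega=q/\rho$, $y=\dot q/\rho^2$ and $D=\langle y,\omega\rangle$, and define a new time by $d\tau=\rho\,dt$. We obtain the autonomous system
\[
\frac{d\omega}{d\tau}=y-D\omega,\qquad\frac{dy_j}{d\tau}=\omega_j(1-\omega_j^2)-2Dy_j,
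\]
on the compact set where $|\omega|=1$ and $|y|=V(\omega)$. Since $d\log\rho/d\tau=D$ is bounded, $\tau\to\infty$. Using $\sum_j\omega_j^2(1-\omega_j^2)=2V(\omega)^2$, we compute
\[
\frac{dD}{d\tau}=3\,|y-D\omega|^2.
\]
So $D$ increases to a limit $D_\infty>0$. By LaSalle's invariance principle, the limit set consists of equilibria with $y=D_\infty\omega$ and $\omega_j(1-\omega_j^2)=2D_\infty^2\omega_j$. At such a point, the non-zero $\omega_j$ are equal, and there are two or three of them. The limit set is finite and connected, so the solution converges to one of these equilibria.

It remains to exclude the case where $\omega_i\to0$ and $\omega_j\to1/\sqrt2$, for some $i,j$. In that case, as $q_i$ is positive and increasing, there is a $\kappa>0$ such that
\[
\frac{d}{dt}\left(\dot q_iq_j-q_i\dot q_j\right)=q_iq_j\left(q_j^2-q_i^2\right)\geq\kappa\rho^3
\]
for late times. Since $\int\rho^3\,dt=\int\rho^2\,d\tau=\infty$, the positive ratio $q_i/q_j$ is eventually increasing. This contradicts $q_i/q_j\to0$.
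\end{proof}

Let $M_\alpha$ be the closure of $M_q$. By Lemma \ref{lemma:local}, we can write $q=(\xi f_1,\xi f_2,f_3)$, where the $f_j$ are smooth positive functions of $\xi^2$. Then $M_\alpha$ is parametrised by
\[
(\eta,\varphi)\mapsto\left(\eta f_1(|\eta|^2),\ \bar\eta e^{-i\varphi}f_2(|\eta|^2),\ e^{i\varphi}f_3(|\eta|^2)\right),
\]
where $\eta$ lies in a disc in $\C$ and $\varphi\in S^1$. As $dq_1/d\xi>0$ and $q_1\to\infty$, the map $(z_1,\arg z_3)$ is a diffeomorphism from $M_\alpha$ to $\C\times S^1$. So $M_\alpha$ is a smooth, properly embedded minimal submanifold. By Lemma \ref{lemma:limit}, its tangent cone at infinity is $C$, with multiplicity one.

A connected $G$-invariant Lagrangian has constant moment map, whereas on $M_\alpha$ we have
\[
|z_1|^2-|z_2|^2=\xi^2\cos2\alpha+O(\xi^4).
\]
Hence $M_\alpha$ is not Lagrangian, and so it is not a translate of any $L_a$. By Proposition \ref{prop:decay}, it has $b\neq0$. This completes the proof of Theorem \ref{thm:B}.

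\section{Singularities near the cone}\label{section:local}

We deduce Theorem \ref{thm:C} from Theorem \ref{thm:A} by a blow-up argument, of the kind used for quadratic cones in \cite{ES}. Let $\mathcal{F}$ be the flat seminorm in $B_1$, and define
\[
d(S)=\inf_{A\in\mathrm{O}(N)}\mathcal{F}\left(S-A_\#C\right).
\]
Note that $C$ has density $\pi/\sqrt3<2$. We use the following facts from \cite{Sim83}. Minimisers of bounded mass are compact, and their weak convergence implies local convergence in the flat norm and as varifolds. By Allard's theorem, the convergence is smooth near regular points of multiplicity one, and the density at a singular point is at least $1+\epsilon_0$, for some $\epsilon_0(N)>0$.

\begin{lemma}\label{lemma:isolated}
There is a $\delta>0$ with the following property. Let $S$ be area-minimising without boundary in $B_1$, with mass at most twice that of the unit $3$-ball, and suppose that $d(S)\leq\delta$. Then $S$ is regular in $B_{1/2}\setminus B_{1/4}$. If $S$ is a cone, then it is congruent to $C$.
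\end{lemma}

\begin{proof}
Consider a sequence $S_k$ with $d(S_k)\to0$. After rotations, it converges smoothly to $C$ away from the origin, which proves the first claim.

If the $S_k$ are cones, their links are graphs of fields $f_k\to0$ over $\Sigma$. By Lemma \ref{lemma:spectrum}(ii) and the implicit function theorem, further small rotations make $f_k$ orthogonal to $\ker(\mathcal{L}-2)$ in $L^2$. The minimal surface equation and Schauder estimates then give $\|f_k\|_{C^{2,1/2}}\leq K\|f_k\|_{C^{2,1/2}}^2$. So $f_k=0$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
It suffices to prove the statement along a subsequence of any subsequence for which $T_k$ has a singular point $x_k\in B_{1/2}$. Since $T_k\to C$ smoothly away from the origin, we have $x_k\to0$.

Let $T_{k,s}$ be the image of $T_k$ under $x\mapsto(x-x_k)/s$. By monotonicity, for large $k$ the mass bound in Lemma \ref{lemma:isolated} holds for $T_{k,s}$, for all $s\leq\tfrac14$. Let $r_k$ be the supremum of those $s\in(0,\tfrac14]$ with $d(T_{k,s})>\delta$, and set $r_k=0$ if there are none. Since $T_k\to C$, we have $r_k\to0$.

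Suppose that $r_k>0$ for infinitely many $k$. Choose $s_k\in(r_k/2,r_k]$ with $d(T_{k,s_k})>\delta$. A subsequence of $T_{k,s_k}$ converges to an entire minimiser $T'$, with mass ratios at most $2$ and with density at least $1+\epsilon_0$ at the origin. By the choice of $r_k$, the dilation of $T'$ by $1/R$ has $d\leq\delta$ for every $R\geq2$. So, by Lemma \ref{lemma:isolated}, any tangent cone of $T'$ at infinity is congruent to $C$.

Theorem \ref{thm:A} now shows that $T'$ is congruent to some $L_a$. The density of $T'$ at the origin exceeds one, so $a=0$ and the origin is the vertex. Then $d(T_{k,s_k})\to0$, which is a contradiction.

Thus $r_k=0$ for large $k$, and Lemma \ref{lemma:isolated} applies at every scale $s\leq\tfrac14$. It shows that $x_k$ is the only singular point in $B_{1/8}(x_k)$, and that every tangent cone at $x_k$ is congruent to $C$. The rest of $B_{1/2}$ contains no singular points, by smooth convergence.
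\end{proof}

\end{document}
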